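# Limiting spectral laws for sparse elliptic matrices, directed Laplacians and non-backtracking matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence of the empirical eigenvalue distribution for three families of non-Hermitian matrices on random graphs of bounded average degree: weighted adjacency matrices with arbitrarily dependent transposed entries, their Laplacians, and the non-backtracking matrix. Each limit is the Brown measure of the corresponding operator on the limiting tree. No density or non-degeneracy condition is placed on the weights. We also prove the sparse elliptic law under the optimal condition $np\to\infty$.

## 1. Introduction

For a square matrix $B$, let $\mu_B$ and $\nu_B$ be the empirical distributions of its eigenvalues and singular values. O'Rourke, Yin and Zhong [OYZ] found the limit of $\mu_B$ for Laplacians of dense elliptic matrices. They pointed out that for sparse elliptic matrices, the convergence predicted in the physics literature had no proof. We prove it, for Laplacians as well.

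### 1.1 Bounded average degree

Let $d:[0,1]^2\to(0,\infty)$ be symmetric, Riemann integrable and bounded away from zero. Let $G$ be the random graph on $[n]$ in which each pair $ij$ is an edge independently with probability $p_{ij}$, where $np_{ij}-d(i/n,j/n)\to0$ uniformly. This includes $G(n,c/n)$ and stochastic block models with positive rates.

For each edge $ij$ with $i<j$, let $(X_{ij},X_{ji})$ be an independent copy of a random vector $(\xi_1,\xi_2)\in\mathbb C^2$. All other entries of $X$ are zero. Let $D$ be the diagonal matrix of row sums of $X$. Let $V=\operatorname{diag}(v_i)$ have i.i.d. entries distributed as $v$, independent of the rest. For fixed $\lambda\in\mathbb C$ put
$$M_n=X-\lambda D+V .$$
We assume only that $\mathbb E(|\xi_1|+|\xi_2|+|v|)^a<\infty$ for some $a\in(0,1]$. The laws of $(\xi_1,\xi_2)$ and $v$ may depend on $n$, provided they converge in total variation and this moment stays bounded.

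The *non-backtracking matrix* $\mathsf N_n$ is indexed by the oriented edges of $G$. Its $(e,f)$ entry is $1$ if $f$ starts where $e$ ends and is not the reversal of $e$, and is $0$ otherwise.

The graph converges locally in probability to a multitype Poisson Galton–Watson tree [BJR]. The root has a uniform label in $[0,1]$, and the children of a vertex with label $x$ form a Poisson process of intensity $d(x,y)\,dy$. Ordering vertices by label, the formulas above define operators $M$ and $\mathsf N$ on this tree. They are affiliated with the tracial von Neumann algebras of the vertex-rooted and edge-rooted tree [AL]. If $\nu_z$ is the distribution of $|M-z|$, the *Brown measure* of $M$ is the probability measure
$$\mu_M=\frac1{2\pi}\nabla_z^2\int\log t\,d\nu_z(t),$$
and similarly for $\mathsf N$. It exists whenever $\int\log^+t\,d\nu_0<\infty$ [HSc], which holds here.

**Theorem 1.** *Weakly in probability, $\mu_{M_n}\to\mu_M$ and $\mu_{\mathsf N_n}\to\mu_{\mathsf N}$.*

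Three cases are of particular interest.

* With $\lambda=0$, the theorem proves the conjecture of Carpenter and O'Rourke [CO] that sparse elliptic matrices with $p=c/n$ have a limiting spectral law.
* With $\lambda=1$, it gives the limit for Markov generators on random digraphs of bounded average degree, with any proportion of reciprocal edges.
* The non-backtracking spectrum of $G(n,c/n)$ has a limit for every $c>0$. Every block model above with constant mean degree $c$ has the same limit, since the unlabelled tree is the same.

The cavity method [RP, MNR] computes these spectra by regularizing the determinant and letting $n\to\infty$ before removing the regularization. Theorem 1 justifies that exchange of limits.

### 1.2 Diverging average degree

The following is the model of [CO]. Let $\xi_1,\xi_2$ be centered with unit variance, with $|\mathbb E\xi_1\overline{\xi_2}|<1$, and with $\omega=\mathbb E\xi_1\xi_2$ satisfying $|\omega|<1$. Independently, let $b_1,b_2$ be Bernoulli$(p)$ variables with $\mathbb P(b_1=b_2=1)/p\to\pi_*$. The pairs $(X_{ij},X_{ji})$, $i<j$, are independent copies of $(b_1\xi_1,b_2\xi_2)$. The diagonal entries are i.i.d. and independent of the pairs. Each is a Bernoulli$(p)$ variable times an independent copy of a fixed centered variable of finite variance.

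**Theorem 2.** *If $p\to0$ and $np\to\infty$, then $\mu_{X/\sqrt{np}}$ converges weakly in probability to the uniform law on the ellipse with semi-axes $1\pm\pi_*|\omega|$ and major axis in direction $\frac12\arg\omega$.*

This is the second conjecture of [CO], for the model without an added deterministic perturbation.

### 1.3 Previous results

At bounded degree, Sah, Sahasrabudhe and Sawhney [SSS] proved convergence for i.i.d. Bernoulli$(c/n)$ entries, and noted that their proof adapts to light-tailed weights. He and Huang [HH] proved the oriented Kesten–McKay law for random regular digraphs. Neither result covers a positive proportion of reciprocal edges, or a diagonal of fluctuating row sums.

For Laplacians with independent weights, Bordenave, Caputo and Chafaï [BCC] require $np\gg\log^6n$. For the non-backtracking matrix, Wang and Wood [WW] require $np\gg\log n$. At bounded degree, its leading eigenvalues and spectral edge were studied in [BLM, Mc], and its bulk was studied non-rigorously in [SKZ].

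The sparse circular law holds whenever $np\to\infty$ [RT]. The sparse elliptic law was proved in [CO] for $np\ge n^{q_n}$ with $q_n\log\log n\to\infty$. Han and Song [HS] proved an elliptic law for doubly stochastic variance profiles of arbitrarily slowly growing bandwidth, for entries with bounded densities.

We do not treat Laplacians with diverging degree, or almost sure convergence.

### 1.4 Method

Two ideas come from [SSS]: following a product of singular values along a random walk, and spreading approximate null vectors by unique-neighbour expansion. We add three ingredients.

1. The walk inserts small trees with two attachment points, in place of rows and columns. Their random *shapes* supply anticoncentration, even for constant weights and a dependent diagonal.
2. A count of forests gives expansion in the presence of reciprocal edges, throughout the supercritical regime.
3. A contraction argument removes the need for any regularity estimate on the limiting singular value law.

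## 2. Reduction to small singular values

Fix a compact set $\Omega\subset\mathbb C$ of positive area that avoids $0$ and the unit circle. From now on **$z$ is uniform on $\Omega$ and independent of everything else**, and $\mathbb P,\mathbb E$ include $z$. Constants may depend on $\Omega$ and the model, but not on $n$. "W.h.p." means with probability tending to $1$. In Sections 2–5, $d_+\ge1$ is an upper bound for $np_{ij}$.

Factoring a monic polynomial $P$ of degree at most $t$ gives
$$\mathbb E\log^-|P(z)|\le Ct,\qquad \mathbb P(|P(z)|<e^{-tu})\le Cte^{-2u}\quad(u\ge0).\tag{2.1}$$

Write singular values in increasing order, $\sigma_1\le\sigma_2\le\cdots$, and set
$$\Delta_k(B)=\sum_{j\le k}\log^+\frac1{\sigma_j(B)} .$$
A sequence $H=H_n(z)$ satisfies **(UI)** if for every $\delta>0$ there is $\gamma>0$ with
$$\limsup_n\mathbb P\big(\Delta_{\lfloor\gamma n\rfloor}(H)>\delta n\big)\le\delta .$$
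The next lemma is a form of Girko's Hermitization; see [BC].

**Lemma 3.** *If $M_n-z$ satisfies (UI) for every $\Omega$, then $\mu_{M_n}\to\mu_M$ in probability. The same holds for $\mathsf N_n$.*

*Proof.* Delete the edges at vertices of degree above $K$, and replace weights of modulus above $K$ by zero. The normalized rank of this change tends to $0$ as $K\to\infty$, both on $G$ and on the tree. For the truncated operators, local convergence gives convergence of $*$-moments. Hence $\nu_{M_n-z}\to\nu_z$ in probability for each $z$.

Since $\sum\sigma_j(B)^a\le\sum|B_{ij}|^a$, the $a$-th moments of these measures are bounded in expectation. So for each $t>0$,
$$\int\log\max(s,t)\,d\nu_{M_n-z}(s)\to\int\log\max(s,t)\,d\nu_z(s)$$
in probability.

If $\Delta_{\lfloor\gamma n\rfloor}\le\delta n$ and $\gamma\log(1/t)>2\delta$, fewer than $\lfloor\gamma n\rfloor$ singular values are below $t$. The left side then differs from $u_n(z)=n^{-1}\log|\det(M_n-z)|$ by at most $\delta$. Thus (UI) gives $u_n(z)\to\int\log s\,d\nu_z$ in probability, jointly in $z$ and the matrix.

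The moment bound and the local square integrability of $\log|\cdot|$ show that $u_n$ is bounded in probability in $L^2$ of every disc. The convergence therefore holds in $L^1_{\rm loc}$, in probability. Taking Laplacians finishes the proof. The same argument applies to $\mathsf N_n$, whose dimension is w.h.p. of order $n$. ∎

For the non-backtracking matrix we use the Ihara–Bass reduction. Let
$$H=(z^2-1)I+\mathrm{Deg}-z\,\mathrm{Adj},\tag{2.2}$$
where $\mathrm{Deg}$ and $\mathrm{Adj}$ are the degree and adjacency matrices of $G$. Write $\mathsf N_n=TS-J$, where $T$ and $S$ are the head and tail incidence matrices and $J$ reverses edges. Then $ST=\mathrm{Adj}$ and $SJT=\mathrm{Deg}$. With $Q=(z+J)^{-1}=(z-J)/(z^2-1)$, the Woodbury identity gives
$$(z-\mathsf N_n)^{-1}=Q+(z^2-1)\,QTH^{-1}SQ .$$
The nonzero singular values of $S$ and $T$ are square roots of degrees. By the inequalities of Weyl, Horn and Jensen,
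$$\Delta_k(z-\mathsf N_n)\le\Delta_k(H)+Ck+k\log(1+2|E(G)|/k).$$

So Theorem 1 follows from (UI) for $H=M_n-z$ and for (2.2). Both matrices have the form
$$H=\operatorname{diag}(h_i)+\sum_{e\in E(G)}W_e ,$$
where $W_e$ acts on the endpoints $i<j$ of $e$. In the two cases,
$$h_i=v_i-z,\quad W_e=\begin{pmatrix}-\lambda\xi_1&\xi_1\\ \xi_2&-\lambda\xi_2\end{pmatrix};\qquad h_i=z^2-1,\quad W_e=\begin{pmatrix}1&-z\\-z&1\end{pmatrix}.$$
For a spanning subgraph $G'$, define $H(G')$ by summing over its edges only. Up to sign, each principal minor of $H(G')$ of order $t$ is a monic polynomial in $z$ of degree at most $2t$. In particular, all these minors are almost surely nonzero.

Write $|W|$ for the sum of the moduli of the entries of $W$, and put $w_i=1+|h_i|+\sum_{e\ni i}|W_e|$. There is an *arc* $i\to j$ if $i\ne j$ and $H_{ij}\neq0$. Arcs do not depend on $z$.

## 3. A criterion for (UI)

### 3.1 Linear algebra

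For an $N\times N$ matrix $B$, let
$$P_k(B)=\prod_{j>k}\sigma_j(B)=\max_{U,V}|\det U^*BV|,$$
where $U,V$ range over $N\times(N-k)$ isometries. For invertible $B$ put
$$T_k(B)=\max_{l\le k}\log P_l(B)=\log|\det B|+\Delta_k(B).$$
This is nondecreasing and concave in $k$. Since $\Delta_k(B)=\max_{l\le k}\log\|\wedge^lB^{-1}\|$, we have $\Delta_k(BB')\le\Delta_k(B)+\Delta_k(B')$.

If $Y$ has rank one, expanding the determinant gives $P_l(B)\le P_l(B+Y)+\|Y\|P_{l+1}(B+Y)$. Applying this twice,
$$T_{k+2}(B+Y)\ge T_k(B)-2\log(1+\|Y\|)\qquad\text{if }\operatorname{rank}Y\le2.\tag{3.1}$$

Let $\tau_k=\exp(-A_1\sqrt{n/k})$, where $A_1$ is a large constant chosen in Section 4. Write $\Pi_F$ for the orthogonal projection onto $F$. Call $B$ **$s$-spread** if the following holds for both $B$ and $B^*$ and for every $k\ge1$:

> If $\dim F=k$ and $\|Bx\|\le\tau_k\|x\|$ on $F$, then $\|\Pi_Fe_j\|\ge\tau_k$ for at least $\max(s,k/2)$ indices $j$.

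Call $k$ *tiny* for $B$ if $\sigma_k(B)\le\tau_k^2/3$. If $k$ is tiny, then $T_k(B)=\log P_k(B)$. Otherwise
$$T_k(B)\le T_{k-1}(B)+\log(3/\tau_k^2).\tag{3.2}$$
Let $B^{ij}$ be $B$ with row $i$ and column $j$ removed.

**Lemma 4.** *Suppose $B$ is $s$-spread and $k$ is tiny. Then there are at least $s$ indices $i$, for each of which at least $s$ indices $j$ satisfy $P_{k-1}(B^{ij})\ge\tau_k^2P_k(B)$.*

*Proof.* Let $E$ be spanned by the bottom $k$ left singular vectors. At least $s$ indices $i$ have $a_i:=\|\Pi_Ee_i\|\ge\tau_k$. Fix one, and let $B_i$ be $B$ with row $i$ replaced by zero. The Gram determinant of $B_i$ on the top $N-k$ right singular vectors of $B$ equals $a_i^2P_k(B)^2$. So $P_k(B_i)\ge a_iP_k(B)$.

Let $F$ be spanned by the bottom $k$ right singular vectors of $B_i$. The same computation for columns gives
$$P_{k-1}(B^{ij})\ge\|\Pi_Fe_j\|\,P_k(B_i).$$
For a unit vector $x\in F$ we have $\|B_ix\|\le\sigma_k(B_i)\le\sigma_k(B)$. The unit vector $u=\Pi_Ee_i/a_i$ satisfies
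$$u^*Bx=a_i(Bx)_i+u^*B_ix,\qquad |u^*Bx|\le\sigma_k(B).$$
Hence $\|Bx\|\le3\sigma_k(B)/a_i\le\tau_k$. Now apply spreadness to $F$. ∎

### 3.2 The walk

**Proposition 5.** *For all $\beta,\delta\in(0,1)$ and $A\ge1$ there are $\theta,\gamma>0$ such that the following holds for every $C\ge1$, every sufficiently small fixed $\varepsilon>0$, and all large $n$.*

*Put $m_0=\lfloor\varepsilon n\rfloor$ and $\ell(k)=C\sqrt{n/(k+1)}$. Let $B_{m_0},\dots,B_0$ be invertible random matrices with sizes in $[n/2,n]$, adapted to $\mathcal F_{m_0}\subset\dots\subset\mathcal F_0$. Suppose that on events $\mathcal E_m\in\mathcal F_m$, for all $k\le3m_0$,*

* **(W1)** $\mathbb P\big(T_k(B_{m-1})\ge T_k(B_m)-\ell(k)\mid\mathcal F_m\big)\ge1-\theta$ *for $k\ge0$;*
* **(W2)** $\mathbb P\big(T_{k-1}(B_{m-1})\ge T_k(B_m)-\ell(k)\mid\mathcal F_m\big)\ge\beta$ *for $k\ge1$.*

*Suppose also that on an event $\mathcal E\subset\bigcap_m\mathcal E_m$,*

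* **(W3)** *there are $\omega_m\ge0$ with $\sum\omega_m\le Cm_0$ such that, for all $k$, $T_{k+2}(B_{m-1})\ge T_k(B_m)-\omega_m$ and $T_{k+2}(B_m)\ge T_k(B_{m-1})-\omega_m$;*
* **(W4)** $T_{m_0}(B_0)-T_0(B_{m_0})\le An$.

*Then $\mathbb P\big(\mathcal E\cap\{\Delta_{\lfloor\gamma m_0\rfloor}(B_0)>\delta n\}\big)\le\delta$.*

*Proof.* Choose $\kappa\in(0,1)$ with $2^\kappa(1-\beta/4)<1$, and assume $\theta\le\beta/12$. Write $\mathrm{err}=C'(\sqrt\varepsilon\,n+n^{3/4})$, with $C'$ large in terms of $C$ and $\beta$.

*Step 1: descent.* Let $m-m'\ge n^{1/4}$. We claim that on $\mathcal E$, outside an event of probability $16\theta/\beta+o(1)$,
$$T_0(B_{m'})\ge T_{\lfloor\kappa(m-m')\rfloor}(B_m)-\mathrm{err}.\tag{3.3}$$

Put $g(t)=\lfloor\kappa t\rfloor$ for $t\ge n^{1/4}$, and $g(t)=0$ otherwise. Define $k_t$ for $t=m-m',\dots,0$, starting from $g(m-m')$. Given $k_t=k$, consider the step from $B_{m'+t}$ to $B_{m'+t-1}$, and set

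* $k'=k-1$ if $k\ge1$ and the inequality inside (W2) holds;
* otherwise, $k'=k$ if the inequality inside (W1) holds;
* otherwise, $k'=k+2$.

If $\mathcal E_{m'+t}$ fails, set $k'=0$ instead. Finally, let $k_{t-1}=\max(k',g(t-1))$.

Then $g(t)\le k_t\le3m_0$. On $\mathcal E$, this step decreases $T_{k_t}(B_{m'+t})$ by at most $\ell(g(t))+\omega_{m'+t}$. These losses sum to at most $\mathrm{err}$. It remains to bound $\mathbb P(k_0>0)$.

If $k\ge1$, the conditional mean of $2^{k'}$ is at most $(1-\beta/2+3\theta)2^k\le(1-\beta/4)2^k$. If $k=0$, that of $2^{k'}1_{k'>0}$ is at most $4\theta$. So $y_t=\mathbb E[2^{k_t}1_{k_t>0}]$ satisfies
$$y_{t-1}\le(1-\beta/4)y_t+4\theta+2^{\kappa(t-1)}1_{t-1\ge n^{1/4}} .$$
Therefore
$$y_0\le\frac{16\theta}\beta+\sum_{t\ge n^{1/4}}\big(2^\kappa(1-\beta/4)\big)^t,$$
which proves the claim.

*Step 2: contraction.* Choose $J$ with $(1-\kappa/9)^JA\le\delta/2$. Let $m_j=\lfloor2^{-j}m_0\rfloor$ for $j\le J$, and $m_{J+1}=0$. Put
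$$\gamma=2^{-J},\qquad T^*=T_{\lfloor\gamma m_0\rfloor}(B_0),\qquad D_j=T^*-T_0(B_{m_j}).$$
By (W3), $T_{3m_j}(B_{m_j})\ge T^*-\mathrm{err}$ for $j\le J$. Also $k=\lfloor\kappa(m_j-m_{j+1})\rfloor\ge\kappa m_j/3$. Concavity and monotonicity give
$$T_k(B_{m_j})\ge(1-\kappa/9)\,T_0(B_{m_j})+(\kappa/9)(T^*-\mathrm{err}).$$
With (3.3), this yields
$$D_{j+1}\le(1-\kappa/9)D_j+2\,\mathrm{err}.$$
Since $D_0\le An$ by (W4), for small $\varepsilon$ we get
$$\Delta_{\lfloor\gamma m_0\rfloor}(B_0)=D_{J+1}\le\delta n/2+18\,\mathrm{err}/\kappa\le\delta n.$$
We used (3.3) only $J+1$ times, so it suffices to take $16(J+1)\theta/\beta\le\delta/2$. ∎

## 4. Approximate null vectors

### 4.1 Small sets

Call a vertex $i$ *$(K,u)$-good* if, for every connected set $T\ni i$ of $G$ with $|T|\le K$ and every spanning subgraph $G'$,
$$\sum_{j\in T}w_j\le e^u,\qquad\|H(G')_T^{-1}\|\le e^{3Ku}.$$
Here $H_T$ denotes a principal submatrix.

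**Lemma 6.** *The probability that $i$ is not $(K,u)$-good is at most $C^Ke^{-au}$.*

*Proof.* Condition on the unweighted graph. Fix $T$, and let $m(T)$ be the number of edges meeting it. The first inequality fails with probability at most $C(K+m(T))e^{-au}$.

There are at most $2^{m(T)}$ matrices $H(G')_T$. By (2.1), each has determinant of modulus at least $e^{-2Ku}$, except with probability $CKe^{-2u}$. The second inequality then follows from $\|H_T^{-1}\|\le\|H_T\|^{|T|-1}/|\det H_T|$.

Finally, counting spanning trees gives
$$\mathbb E\sum_T4^{m(T)}\le\sum_{t\le K}(4ed_+e^{3d_+})^t,$$
so a union bound completes the proof. ∎

Given $\delta$, take $A_0$ large, and call $i$ *$K$-bad* if it is not $(K,A_0K^2)$-good. By Markov's inequality, with probability at least $1-\delta$,
$$\text{for every }K\ge1,\text{ at most }e^{-K}n\text{ vertices are }K\text{-bad}.\tag{4.1}$$

### 4.2 The subcritical and critical cases

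Let $q_{ij}=\mathbb P(i\to j)$, and let $\mathfrak r_n$ be the spectral radius of $(q_{ij})$. It suffices to prove Theorem 1 along subsequences on which $\mathfrak r_n\to\mathfrak r$.

Let $\chi_1,\chi_2$ be the limiting probabilities that the two off-diagonal entries of $W_e$ are nonzero. If $\chi_1\chi_2>0$, then $q_{ij}\asymp1/n$ for $i\ne j$. The entries of each Perron vector of $(q_{ij})$ are then comparable to one another, uniformly in $n$.

**Lemma 7.** *If $\chi_1\chi_2=0$ or $\mathfrak r\le1$, then $H$ satisfies (UI).*

*Proof.* Let $Z_t$ count the vertices at directed distance $t$ from a given vertex. If $\chi_1\chi_2=0$, only monotone paths contribute in the limit, so $\mathbb EZ_t\le d_+^t/t!+o(1)$.

Otherwise $\mathbb EZ_t\le C\mathfrak r_n^t$. Given the exploration so far and $Z_t\le m$, we have $Z_{t+1}=0$ with probability at least $e^{-2d_+m}$. Hence $\sum_t\mathbb P(1\le Z_t\le m)\le e^{2d_+m}$, and
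$$\limsup_n\mathbb P(Z_t>0)\le C/m+e^{2d_+m}/t\qquad\text{for every }m.$$
In both cases, the number of vertices reachable from a given vertex is uniformly tight.

Let $Q$ be the set of vertices from which at most $K$ vertices are reachable. Then $\limsup_n\mathbb E|Q^c|/n\to0$ as $K\to\infty$. No arc leaves $Q$. So $H=(H_Q\oplus I)H'$, where $H'$ has the rows of the identity on $Q$ and the rows of $H$ on $Q^c$.

Let $H''$ consist of the latter rows. Then $H'^*H'\le I+H''^*H''$, and Hadamard's inequality gives
$$\Delta_k(H')\le\sum_{i\notin Q}\log(1+w_i)-\log|\det H_{Q^c}|.$$
By Cauchy–Schwarz and (2.1), the expectation of this bound is an arbitrarily small multiple of $n$ when $K$ is large.

Row $i$ of $H_Q^{-1}$ is a row of $H_T^{-1}$, where $T$ is the set reachable from $i$. Let $y_i$ be $\log^+$ of its norm, with $y_i=0$ off $Q$. Lemma 6 gives $\mathbb Ey_i^2\le C_K$. By Cauchy–Binet and Hadamard's inequality,
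$$\Delta_k(H_Q\oplus I)\le k\log(en/k)+\Big(k\sum_iy_i^2\Big)^{1/2}.$$
Choose $K$ large and then $k/n$ small. ∎

### 4.3 Expansion in the supercritical case

Until the end of Section 5, assume $\chi_1\chi_2>0$ and $\mathfrak r>1$.

Fix small constants $\alpha,\rho,c,c_0>0$. Let $R=\{1,\dots,\lfloor\rho n\rfloor\}$ and $s_*=\lfloor\alpha n\rfloor$. For $1\le s\le s_*$ write
$$L=\log(n/s),\qquad r=cs/L .$$
Let $S\subset S'$ with $|S'|=s$. A *witness* is a vertex $i\notin S'\cup R$ that has exactly one $G$-neighbour $j$ in $S'$, with $j\in S\setminus R$ and $|H_{ij}|\ge c_0$.

The pair $(S,S')$ is an *obstruction* if

1. $|S'\setminus S|\le r$;
2. $S'$ is spanned by a forest of arcs directed towards at most $3r$ roots;
3. there are at most $r+1$ witnesses.

**Lemma 8.** *If $\alpha,\rho,c,c_0$ are sufficiently small, then w.h.p. there is no obstruction.*

*Proof.* Put $d_j=\sum_iq_{ij}$. Choose $\psi$ with $\sum_i\psi_iq_{ij}=\mathfrak r_n\psi_j$ and $\psi_-\le\psi_j\le1$, where $\psi_->0$ is a constant. Let $C_1=e^{d_++2}$, and define
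$$x_j=\begin{cases}1-t\psi_j,&j\notin R,\\ C_1,&j\in R,\end{cases}\qquad y_j=\exp\big(7\zeta-d_j1_{j\notin R}\big).$$
Choose $t\le1/2$ small, and then $\zeta$ and $\rho$ small, so that
$$t^2+7\zeta+C_1d_+\rho\le\min\{1,\ t(\mathfrak r_n-1)\psi_-\}.$$
Since $\sum_iq_{ij}x_i\le d_j-t\mathfrak r_n\psi_j+C_1d_+\rho$, we get
$$y_j\exp\Big(\sum_iq_{ij}x_i\Big)\le x_j\qquad\text{for all }j.$$
Give a forest the weight $\prod_{i\to j}q_{ij}\prod_jy_j$, with products over its arcs and vertices. By induction on depth, the total weight of the trees rooted at $j$ is at most $x_j\le C_1$.

Now fix $S$ and $S'$. The number of witnesses is a sum of independent indicators, independent of the edges inside $S'$. If $\alpha,\rho,c,c_0$ are small in terms of $\zeta$, its mean $\mu$ satisfies
$$\mu\ge\sum_{j\in S'\setminus R}d_j-2\zeta s .$$
An obstruction has a root, so $3r\ge1$ and $r+1\le4r$. Evaluating the generating function at $s/n$ gives
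$$\mathbb P(\text{at most }4r\text{ witnesses})\le e^{4cs}e^{-(1-\alpha)\mu}\le\exp\Big(4\zeta s-\sum_{j\in S'\setminus R}d_j\Big).$$
For small $c$, there are at most $e^{\zeta s}$ choices of $S$ given $S'$, and
$$\sum_{u\le3r}\binom nuC_1^u\le\Big(\frac{eC_1n}{3r}\Big)^{3r}\le e^{\zeta s}.$$
The arcs of a forest use distinct pairs, so they are independent. Summing over forests, the expected number of obstructions of size $s$ is at most $e^{(4+1+1-7)\zeta s}=e^{-\zeta s}$. The condition $3r\ge1$ forces $s\to\infty$ with $n$, so the sum over $s$ tends to zero. ∎

For $f:[n]\to\mathbb C^k$, let $f^*_1\ge f^*_2\ge\cdots$ be the norms $\|f_i\|$ in decreasing order.

**Lemma 9.** *Suppose (4.1) holds and there is no obstruction. Let $G'$ be obtained from $G$ by deleting some edges that meet $R$. If $1\le k\le n$ and $\|(H(G')f)_i\|\le\eta$ for all $i$, then*
$$f^*_{\lceil k/2\rceil}\le\exp\big(C\log^5(3n/k)\big)\max(f^*_{s_*},\eta).\tag{4.2}$$

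*Proof.* We first show that for $s<s_*$,
$$f^*_{s-\lfloor r\rfloor}\le e^{C'L^3}\max(f^*_{s+1},\eta).\tag{4.3}$$
Let $S\subset S'$ index the $s-\lfloor r\rfloor$ and the $s$ largest norms. Put $K=\lceil L/c\rceil$. For $c\le1/2$, the number of $K$-bad vertices is at most $e^{-K}n\le r$. Suppose (4.3) fails, with $C'$ large.

Consider the digraph of $H(G')$ on $S'$. Let $T$ be a strongly connected component with no outgoing arc in this digraph. The equations on $T$ read
$$H(G')_Tf_T=(H(G')f)_T-H(G')_{T\times(S')^c}f_{(S')^c}.$$
If $|T|\le K$ and $T$ contains a vertex $i\in S$ that is not $K$-bad, they give
$$\|f_i\|\le2e^{4A_0K^3}\max(f^*_{s+1},\eta),$$
a contradiction. So each such $T$ has more than $K$ vertices, meets $S'\setminus S$, or contains a bad vertex. There are at most $s/K+2r\le3r$ such components. Choose a root in each. Every vertex of $S'$ has a directed path to a root, which gives the required forest.

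If $i$ is a witness, its edge to $S$ survives in $G'$. Row $i$ then gives
$$c_0f^*_{s-\lfloor r\rfloor}\le\eta+w_if^*_{s+1}.$$
So every witness is $K$-bad, and $(S,S')$ is an obstruction. This contradiction proves (4.3).

Iterate (4.3) from the index $s_*$ until the index is at most $\lceil k/2\rceil$. With $L_k=\log(3n/k)$, each step multiplies the index by at most $1-c/(2L_k)$ and costs a factor of at most $e^{C'L_k^3}$. There are $O(L_k^2)$ steps, which gives (4.2). ∎

These arguments also apply to the transpose of $H$, whose matrix of arc probabilities has the same spectral radius.

**Corollary 10.** *If $A_1$ is large, the following holds with probability at least $1-2\delta$ for large $n$. For every $G'$ as in Lemma 9, every Schur complement $B$ obtained from $H(G')$ by eliminating a subset of $R$ is $(s_*-|R|)$-spread.*

*Proof.* Let $F$ be as in the definition of spreadness. Let $f_j$ be row $j$ of a matrix whose columns are an orthonormal basis of $F$. Then $\|f_j\|=\|\Pi_Fe_j\|\le1$ and $\sum\|f_j\|^2=k$. So at least $k/2$ indices have $\|f_j\|\ge\sqrt{k/2n}$.

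Extend $f$ to the eliminated vertices so that $H(G')f$ vanishes there. Lemma 9 applies with $\eta=\tau_k$. For large $A_1$,
$$\tau_k<\sqrt{k/2n}\,\exp\big(-C\log^5(3n/k)\big)\qquad\text{for all }k\le n.$$
Hence $f^*_{s_*}\ge\tau_k$. The argument for $B^*$ is the same. ∎

Fix the constants of Lemma 8 with, in addition, $(1+2d_+)\rho\le\alpha/8$.

## 5. Inserting trees: proof of Theorem 1

There are three cases, determined by the limiting laws.

* **(A)** $H=M_n-z$, and either $\lambda\ne0$ or $\mathbb P(\xi_1\xi_2\ne0)>0$.
* **(B)** $H=M_n-z$, with $\lambda=0$ and $\xi_1\xi_2=0$ almost surely.
* **(C)** $H$ is given by (2.2).

### 5.1 Gadgets

Fix a large integer $q$. A *template* with parameter $t$ is a tree with two *ports*, called in and out, and interior vertices $1,\dots,s(t)$.

In case (A), $t=(t_1,t_2,t_3)\in[q]^3$ and $s(t)=t_1+t_2+t_3+1$. The *centre* $s(t)$ is joined to both ports. The first $t_1$ interior vertices are leaves at the in-port, the next $t_2$ are leaves at the out-port, and the next $t_3$ are leaves at the centre.

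In cases (B) and (C), $t\in[q]$ and $s(t)=t+1$. The template is the path from the in-port through $1,\dots,t+1$ to the out-port.

A *gadget* $g=(t,i,j,I)$ is the copy of a template with in-port $i\notin R$, out-port $j\notin R$, and interior mapped increasingly onto $I\subset R$. Let $G_R$ consist of the edges of $G$ that meet $R$. The gadget is *present* if it is a connected component of $G_R$ and every step of its path from $i$ to $j$ is an arc. A component is a gadget in at most one way, because $\min I$ identifies the in-port.

Define
$$\operatorname{odds}(g)=\prod_{e\in g}\frac{p_e}{1-p_e}\prod_{xy\text{ on the path}}\mathbb P(x\to y\mid xy\in E(G))\asymp n^{-s(t)-1}.$$
The number of isolated vertices in $R$ is w.h.p. $(\rho'+o(1))n$, for a constant $\rho'>0$. *Mark* each present gadget independently with probability
$$\frac{\iota\,s(t)!\,(\rho'n)^{-s(t)}}{n\operatorname{odds}(g)},$$
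where the constant $\iota>0$ is small enough that this is at most $1$. These probabilities are bounded below. By Chebyshev's inequality, w.h.p. at least $c_qn$ gadgets are marked, for some $c_q>0$.

Take $\varepsilon<c_q$, and condition on there being at least $m_0=\lfloor\varepsilon n\rfloor$ marked gadgets. Choose a uniformly random ordered list $g_1,\dots,g_{m_0}$ of distinct marked gadgets. Let $G_m$ be $G$ without the edges of $g_1,\dots,g_m$. None of this depends on $z$.

A vertex is *free at time $m$* if it meets no edge of $G_m\cap G_R$. Let $\mathcal F_m$ be generated by:

* $z$ and the list $g_{m+1},\dots,g_{m_0}$;
* $G_m$, with its marks and edge weights;
* the $v_i$, except at the free vertices of $R$.

Let $b=\max_ts(t)$, and let $N_m$ count the free vertices of $R$. For small $\varepsilon$, w.h.p. the following holds for all $m$:
$$\Big|\frac{N_m}{\rho'n}-1\Big|\le\frac1{10b},\quad\text{and all but }\frac{\alpha n}8\text{ vertices are free and outside }R.\tag{5.1}$$

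**Lemma 11.** *Let $\varepsilon$ be small and $n$ large. Given $\mathcal F_m$ satisfying (5.1):*

1. *The ports of $g_m$ form a uniform ordered pair of distinct free vertices outside $R$.*
2. *Its parameter is independent of the ports, with law at most twice the uniform law.*
3. *Given $g_m$, its edge and interior vertex weights are independent with their original laws, except that the forward entries on its path are conditioned to be nonzero.*

*Proof.* Adding a marked gadget on free vertices multiplies the probability of a configuration by its odds times its marking probability. It changes no other component of $G_R$. The total number of marked gadgets is determined by $\mathcal F_m$.

So the conditional law of $(g_1,\dots,g_m)$ is proportional to
$$\prod_{l\le m}s(t_l)!\,(\rho'n)^{-s(t_l)},$$
over disjoint placements on free vertices. This gives the first and third assertions, and the independence in the second.

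Let $Z(N)$ be the total weight of the other $m-1$ gadgets when $N$ vertices of $R$ remain available. The probability of the parameter $t$ is proportional to
$$\binom{N_m}{s(t)}\,s(t)!\,(\rho'n)^{-s(t)}\,Z(N_m-s(t)).$$
The ratio $Z(N-1)/Z(N)$ is the probability that a given available vertex is unused. By symmetry it lies in $[1-bm_0/N,1]$. With (5.1), the displayed quantities are therefore within a factor $2$ of one another when $\varepsilon$ is small. ∎

Let $\Gamma_m=\sum_{e\in g_m}W_e+\operatorname{diag}(h_l)_{l\in I}$ be the matrix of $g_m$. Let $Y_m$ be its $2\times2$ Schur complement on the ports, with indices $1$ for in and $2$ for out. Every vertex of $R$ precedes every port, so the orientation of each weight is determined by the template. Thus, under (5.1), $Y_m$ is conditionally independent of the ports.

Let $B_{m_0}$ be $H(G_{m_0})$ with the free vertices of $R$ removed, and set
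$$B_{m-1}=B_m+Y_m,$$
with $Y_m$ placed at the ports of $g_m$. Each $B_m$ is $\mathcal F_m$-measurable. It is a Schur complement of $H(G_m)$ as in Corollary 10.

### 5.2 Anticoncentration

Fix a matrix $B$, two ports, and isometries $U,V$. Then
$$\varphi(Y):=\det U^*(B+Y)V=\varphi_0+\sum_{k,l=1}^2\varphi_{kl}Y_{kl}+\varphi_2\det Y,$$
where
$$\varphi_{11}\varphi_{22}-\varphi_{12}\varphi_{21}=\varphi_0\varphi_2 .\tag{5.2}$$
Indeed, if $\varphi_0\ne0$, then $\varphi(Y)=\varphi_0\det(I+YZ)$ for a $2\times2$ matrix $Z$. The general case follows by continuity.

Put $[\varphi]=\max(|\varphi_0|,|\varphi_{12}|)$ in cases (A) and (B). Put $[\varphi]=\max(|\varphi_0|,|\varphi_{12}+\varphi_{21}|)$ in case (C).

**Lemma 12.** *Given $\theta,\delta>0$, there are $q$, $c_1>0$ and $\Omega'\subset\Omega$ with $\mathbb P(z\notin\Omega')\le\delta$ such that the following holds. For $z\in\Omega'$, large $n$, and every $\varphi$ as above, a gadget with the law in Lemma 11 satisfies*
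$$|\varphi(Y)|\ge c_1[\varphi]\quad\text{with probability at least }1-\theta.$$

*Proof.* At the cost of a factor $2$ and an error $o(1)$ in the failure probability, take $t$ uniform and use the limiting weight laws. We use two facts.

(i) Let $S_t$ be a random walk whose i.i.d. steps are not almost surely zero, with $t$ uniform on $[q]$. The largest atom of $S_t$ tends to $0$ as $q\to\infty$. For constant steps it equals $1/q$. Otherwise this follows from the Kolmogorov–Rogozin inequality [E].

(ii) For a finite-dimensional random vector $\Xi$, compactness gives
$$\lim_{u\downarrow0}\ \sup_{\|x\|=1}\mathbb P(|x\cdot\Xi|\le u)=\sup_{\|x\|=1}\mathbb P(x\cdot\Xi=0).$$

*Case (A).* Eliminating a leaf adds
$$-\lambda\xi_2-\frac{\xi_1\xi_2}{v-\lambda\xi_1-z}$$
to the diagonal entry of its neighbour. With positive probability this is a nonzero rational function of $z$. So (i) applies to sums of these terms, for almost every $z$. Call the resulting largest atom $a_q(z)$.

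Condition on the weights of the two path edges and of the centre. After the leaves are eliminated, the diagonal entries at the two ports and at the centre are independent, with atoms at most $a_q(z)$.

Now eliminate the centre. The entry $y=Y_{12}$ is a fixed nonzero number divided by the centre's diagonal entry, and $Y_{21}=\varkappa y$ for a fixed $\varkappa$. Thus $y$ has atoms at most $a_q(z)$. Given $y$, the entries $Y_{11},Y_{22}$ are independent with the same bound on their atoms. We have
$$\varphi=\varphi_0+\varphi_{11}Y_{11}+\varphi_{22}Y_{22}+(\varphi_{12}+\varkappa\varphi_{21})y+\varphi_2(Y_{11}Y_{22}-\varkappa y^2).$$
Exposing one variable at a time, a nonzero polynomial of this form vanishes with probability at most $4a_q(z)$.

Suppose its five displayed coefficients have modulus at most $1$. By (5.2), the numbers $\varphi_{12}$ and $\varkappa\varphi_{21}$ have sum at most $1$ and product at most $2|\varkappa|$ in modulus. So $|\varphi_{12}|\le1+\sqrt{2|\varkappa|}$. The five coefficients therefore control $[\varphi]$.

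*Case (B).* The path carries arcs in one direction only. The only nonzero entry of $Y$ is $y=Y_{12}$, so $\varphi=\varphi_0+\varphi_{12}y$. Up to an independent summand, $\log|y|$ is a random walk with $t$ steps distributed as $\log|\xi_1|-\log|v-z|$, conditioned on $\xi_1\ne0$. For almost every $z$ the step is not almost surely zero. By (i), the largest atom $a_q(z)$ of $y$ tends to $0$.

*Case (C).* The solutions of the interior equations along a path are combinations of $z^l$ and $z^{-l}$. With $y=z^{-t-2}$ this gives
$$Y=\frac{z^2-1}{1-y^2}\begin{pmatrix}y^2&-y\\-y&y^2\end{pmatrix}.$$
Hence $(1-y^2)\varphi(Y)$ is a polynomial of degree at most $2$ in $y$. Its constant coefficient is $\varphi_0$, and its linear coefficient is $-(z^2-1)(\varphi_{12}+\varphi_{21})$. Since $|z|\notin\{0,1\}$, the variable $y$ is uniform on $q$ distinct values. Put $a_q(z)=1/q$.

In each case, apply (ii) conditionally on $z$ and on the weights fixed above. It gives
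$$\lim_{u\downarrow0}\ \sup_\varphi\mathbb P\big(|\varphi(Y)|<u[\varphi]\big)\le4a_q(z).$$
By dominated convergence, the mean of the supremum is as small as we wish if $q$ is large and then $u=c_1$ is small. Markov's inequality in $z$ gives $\Omega'$. ∎

### 5.3 Checking the criterion

Let $\mathcal E_m$ be the event that $z\in\Omega'$, that (5.1) holds at time $m$, and that $B_m$ is $(3\alpha n/4)$-spread. By Corollary 10, all these events hold together with probability $1-O(\delta)$. Put $\beta=\alpha^2/8$, and write $B=B_m$, of size $N$.

**(W1).** Choose $l\le k$ and isometries attaining $P_l(B)=e^{T_k(B)}$. Then $|\varphi_0|=e^{T_k(B)}$, and Lemma 12 gives (W1) with loss $\log(1/c_1)$.

**(W2).** If $k$ is not tiny, use (3.2) and (W1) for $k-1$. So let $k$ be tiny. We show that for at least $(\alpha n/2)^2$ admissible pairs of ports $(i,j)$, there are isometries with $N-k+1$ columns for which
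$$[\varphi]\ge\tau_k^4P_k(B).\tag{5.3}$$
Lemmas 11 and 12 then give (W2).

In cases (A) and (B), Lemma 4 and (5.1) give that many pairs with $P_{k-1}(B^{ij})\ge\tau_k^2P_k(B)$. Take isometries attaining $P_{k-1}(B^{ij})$, extend them by zero, and append the columns $e_i$ and $e_j$ respectively. Then $|\varphi_{12}|=P_{k-1}(B^{ij})$.

In case (C), $B$ is complex symmetric. For $k=1$, use the same pairs with $U=V=I$. Then $\varphi_{12}=\varphi_{21}=\pm\det B^{ij}$.

For $k\ge2$, the Takagi factorization gives an orthonormal basis $(u_l)$ with $u_l^{\mathsf T}Bu_{l'}=\sigma_l\delta_{ll'}$. The bilinear form $x^{\mathsf T}Bx'$ vanishes on a subspace $F\subset\operatorname{span}(u_1,\dots,u_k)$ of dimension $\lfloor k/2\rfloor$. Since $\tau_{\lfloor k/2\rfloor}\ge\tau_k^2$, spreadness gives $3\alpha n/4$ indices $i$ with $\|\Pi_Fe_i\|\ge\tau_k^2$.

For any two such indices $i,j$, some unit vector $x\in F$ has $|x_ix_j|\ge\tau_k^4/2$. To find it, add the two normalized projections with their phases aligned, and normalize. Take $V=(x,u_{k+1},\dots,u_N)$ and $U=\overline V$. Then $\varphi_{12}=\varphi_{21}=x_ix_jP_k(B)$, which proves (5.3).

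**(W3).** Put $Z_m=\log\big(2+|\Gamma_m|+\|(\Gamma_m)_I^{-1}\|\big)$. The moment assumption and (2.1) give $\mathbb EZ_m\le C_q$. So with probability at least $1-\delta$,
$$\sum_mZ_m\le C_qm_0/\delta .\tag{5.4}$$
By (3.1), (W3) holds with $\omega_m=2\log(1+\|Y_m\|)\le8Z_m$.

**(W4).** The index set of $B_{m_0}$ does not depend on $z$, so (2.1) applies to its determinant. Hadamard's inequality gives
$$T_{m_0}(B_0)\le\tfrac12\log\det(I+B_0B_0^*)\le\sum_i\log(1+w_i)+\sum_m\omega_m .$$
For small $\varepsilon$ the last sum is at most $n$. So (W4) holds with probability $1-O(\delta)$, with a constant $A=A(\delta)$ **independent of $q$**.

The constants can thus be chosen in this order: $\beta$ and $A$; then $\theta,\gamma$ from Proposition 5; then $q,c_1,\Omega'$ from Lemma 12; then $C$; and finally $\varepsilon$. Proposition 5 gives $\Delta_k(B_0)\le\delta n$ for $k=\lfloor\gamma m_0\rfloor$, with probability $1-O(\delta)$.

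It remains to return to $H$. Block elimination writes $H$ as a product of three matrices. The middle one is the direct sum of $B_0$, the gadget interiors, and the entries $h_i$ at the isolated vertices of $R$. The outer two are unipotent and act separately on the disjoint gadgets, with inverses of norm at most $e^{3Z_m}$ on $g_m$. Hence
$$\Delta_k(H)\le\Delta_k(B_0)+C_q\sum_mZ_m+\Big(k\sum_i(\log^-|h_i|)^2\Big)^{1/2}.$$
By (5.4) and (2.1), for small $\varepsilon$ the last two terms are at most $\delta n$ with probability $1-O(\delta)$. Since $\delta$ was arbitrary, $H$ satisfies (UI). Together with Lemmas 3 and 7, this proves Theorem 1. ∎

## 6. Diverging degree: proof of Theorem 2

Now put $d=np$ and $H=X/\sqrt d-z$. Assuming only $np\to\infty$, Carpenter and O'Rourke show that for almost every $z$, $\nu_H$ converges in probability to a law whose logarithmic integral is the potential of the uniform law on the ellipse. As they note after their main theorem, their growth condition is used only for the small singular values. By the proof of Lemma 3, it suffices to prove (UI).

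We apply Proposition 5 with $\beta=1/2$. Let $B_m$ be the leading $(n-m)\times(n-m)$ block of $H$, and let $\mathcal F_m=\sigma(z,B_m)$.

The matrix $B_{m-1}-(B_m\oplus1)$ has rank at most $2$, and its norm has bounded mean. So (3.1) gives (W3) with probability $1-\delta$. Condition (W4) follows from (2.1) and $\mathbb E\sum|H_{ij}|^2=O(n)$. This fixes $A$ and $\theta$. Let $K_0$ be large in terms of $\theta$, and put $s_*=\lceil K_0/p\rceil=o(n)$.

### 6.1 Spreadness

Let $G$ join $i$ and $j$ when at least one of their two Bernoulli variables equals $1$. This has probability at most $2p$.

We need Lemma 6 only for principal submatrices of $H$, so the factor $2^{m(T)}$ disappears. Its proof then gives the bound $(Cd)^{K+1}e^{-au}$, with $a=1$. Thus (4.1) holds for all $K\ge\log d$, with probability at least $1-\delta$.

Define obstructions as before, with $c=1/2$, $R=\emptyset$ and the new $s_*$. A witness must now have $i\le n/2$ and $|X_{ij}|\ge c_0$. An *obstruction at $i_0$* may have $i_0$ as one additional root.

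For given $S,S'$ and small $c_0$, the mean number of witnesses is at least
$$(n/2-s)(s/2)\,c_0p\,(1-2p)^s\ge c_2ds,$$
where $c_2=c_2(K_0)>0$. There are at most $C^s$ choices of the roots other than $i_0$, and at most $2^s$ choices of $S$ given $S'$. With $u$ given roots, the expected number of forests on $s$ vertices is at most
$$\binom n{s-u}(sp)^{s-u}\le(ed)^s.$$
By a Chernoff bound, the probability of an obstruction at a given $i_0$ is at most
$$\sum_{s\ge1}(C'd)^se^{-c_2ds/2}=o(1).$$
So w.h.p. there is no ordinary obstruction, and only $o(n)$ vertices $i_0$ have one.

The proof of Lemma 9 now applies to every $B_m$. Indeed, $K=\lceil2L\rceil\ge\log d$ for large $n$, and the extra factor $\sqrt d$ in the witness inequality is absorbed by $e^{C'L^3}$. As in Corollary 10, every $B_m$ is $s_*$-spread.

If there is no obstruction at $i_0$, then (4.2) holds without any hypothesis on row $i_0$. That row accounts for at most one extra witness and one extra component, which we root at $i_0$.

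Apply this to $f=B_m^{-1}e_i$, with $i_0=i$, $k=1$ and $\eta=0$. By (4.1), $f_1^*\ge1/w_i\ge e^{-C\log^2n}$. Cramer's rule then shows that for at least $n/4$ indices $i$,
$$|\det B_m^{ij}|\ge e^{-C\log^5n}|\det B_m|\quad\text{for at least }s_*\text{ indices }j.\tag{6.1}$$
Let $\mathcal E_m$ be the event that $B_m$ is $s_*$-spread and has this property. All these events hold together with probability $1-O(\delta)$.

### 6.2 Adding a row and a column

Let $Y_i$ be independent random vectors in a Euclidean space, and let $Y_i'$ be independent copies. With $Q=\sum_i\mathbb P(\|Y_i-Y_i'\|\ge t)$,
$$\sup_x\mathbb P\Big(\Big\|\sum_iY_i-x\Big\|\le u\Big)\le C(1+u/t)\,Q^{-1/2},\tag{6.2}$$
where $C$ is absolute.

On the real line, this is Esseen's form of the Kolmogorov–Rogozin inequality [E]. In general, take the inner product with a standard real Gaussian vector $g$. With probability at least $1/3$ over $g$, the projected variables have parameter at least $Q/4$ at scale $t/2$. For each fixed $y$, we have $|\langle g,y\rangle|\le2\|y\|$ with probability at least $0.95$. Fubini's theorem gives (6.2).

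Write
$$B=B_m,\qquad B'=B_{m-1}=\begin{pmatrix}B&y\\x^{\mathsf T}&h\end{pmatrix}.$$
The pairs $(x_i,y_i)$ are i.i.d. and independent of $\mathcal F_m$ and $h$. The variables $\xi_1,\xi_2$ are linearly independent. By compactness, there is $c_3>0$ with
$$\mathbb P\big(|y_i+\zeta x_i|\ge c_3/\sqrt d\big)\ge c_3p\qquad\text{for all }\zeta\in\mathbb C,\tag{6.3}$$
and likewise with $x$ and $y$ exchanged. A pair vanishes with probability at least $1-2p$. So, after decreasing $c_3$, the same bounds hold for signed sums of two or four independent copies.

Both (W1) and (W2) follow from the next lemma.

**Lemma 13.** *On $\mathcal E_m$, for each $0\le k\le3m_0$, with conditional probability at least $1-\theta$,*
$$T_k(B')\ge T_{k+1}(B)-C\sqrt{n/(k+1)} .$$

*Proof.* *First suppose $k=0$.* We have
$$\det B'=h\det B+\sum_{i,j}c_{ij}y_ix_j,\qquad c_{ij}=\pm\det B^{ij}.$$
If $1$ is tiny, use Lemma 4. Otherwise use (6.1) and (3.2). Either way, at least $s_*$ rows of $(c_{ij})$ each contain $s_*$ entries of modulus at least $t=e^{T_1(B)-C\sqrt n}$.

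A random partition shows that the indices can be split into $I$ and $J$ so that at least $s_*/4$ rows in $I$ each have $s_*/4$ such entries in $J$. Call these rows *designated*.

We use the decoupling argument of [CTV]. Let $(\tilde x,\tilde y)$ be the difference of two independent copies of $(x,y)$. Conditioning on $h$ and applying Cauchy–Schwarz twice,
$$\mathbb P\big(|\det B'|\le t/d\big)^4\le\mathbb P\Big(\Big|\sum_{i\in I}(\alpha_i\tilde y_i+\beta_i\tilde x_i)\Big|\le4t/d\Big),$$
where $\alpha_i=\sum_{j\in J}c_{ij}\tilde x_j$ and $\beta_i=\sum_{j\in J}c_{ji}\tilde y_j$.

By (6.2), each designated row has $|\alpha_i|\ge t/\sqrt d$, except with probability $O(K_0^{-1/2})$. By Markov's inequality, at least half of them do, except with probability of the same order. Condition on the variables indexed by $J$, and apply (6.2) and (6.3) to the sum over $I$. The right side is then $O(K_0^{-1/2})$, which is at most $\theta^4$ for large $K_0$. Since $d\le n$, this proves the case $k=0$.

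*Next suppose $k\ge1$ and $k+1$ is tiny.* Take two disjoint sets of $k'=\lfloor(k+1)/2\rfloor$ indices in $[k+1]$. Let $E$ be spanned by the left singular vectors indexed by the first set, and $F$ by the right singular vectors indexed by the second.

For unit vectors $u\in E$ and $u'\in F$, we have $u^*Bu'=0$. Compress $B'$ to the singular vectors of $B$ with index above $k+1$ and the new coordinate, together with $u$ on the left and $u'$ on the right. The determinant has modulus $P_{k+1}(B)\,|u^*y|\,|x^{\mathsf T}u'|$. Therefore
$$P_k(B')\ge P_{k+1}(B)\,\|\Pi_Ey\|\,\|\Pi_F\bar x\| .$$
Since $\sigma_{k+1}(B)\le\tau_{k'}$, at least $s=\max(s_*,k'/2)$ indices have $\|\Pi_Ee_i\|\ge\tau_{k'}$. By (6.2),
$$\mathbb P\Big(\|\Pi_Ey\|\le K_0^{-1/2}\tau_{k'}\sqrt{s/n}\Big)=O(K_0^{-1/2}).$$
The same bound holds for $\|\Pi_F\bar x\|$. This proves the second case.

*Finally suppose $k\ge1$ and $k+1$ is not tiny.* By (3.2), it suffices to compare $T_k(B')$ with $T_k(B)$. If $k$ is tiny, apply one of the previous cases to $k-1$, and use $T_k(B')\ge T_{k-1}(B')$. Otherwise use (3.2) again, together with the interlacing bound $T_k(B')\ge T_{k-1}(B)$. ∎

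Proposition 5 now gives (UI) for $H=B_0$, and Theorem 2 follows. ∎
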